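\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\PP{\mathbb P}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\cO{\mathcal O}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cL{\mathcal L}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Hartshorne's conjecture for Fano and Calabi--Yau manifolds]
{Hartshorne's conjecture for Fano and Calabi--Yau\\ manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth $n$-dimensional subvariety of $\PP^{n+c}$ which is not of general type is a complete intersection as soon as $n\geq Cc^4\log c$, where $C$ is an absolute constant. No assumption is made on its degree or on its equations.

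As an application, we show that a globally generated vector bundle on $\PP^N$ with $c_1\leq N+1$ splits if its rank is small compared with $N$.

Our technique is to find the equations one at a time by estimating the Hilbert polynomial near the smallest Chern root of the normal bundle. Multisecant lines then force these equations to be transverse.
\end{abstract}

\maketitle

\section{Introduction}

Hartshorne conjectured in 1974 that a smooth subvariety of projective space whose dimension $n$ is more than twice its codimension $c$ is a complete intersection \cite{hartshorne}. Even the weak form of the conjecture, in which $n$ may be as large as we like in terms of $c$, is open for every $c\geq2$. The case of Fano manifolds has received particular attention, see \cite{ionescu-russo}. It is known in codimension two \cite{ballico-chiantini}, whereas the results in higher codimension restrict the degree of the variety or its defining equations. In this paper we prove the weak form of the conjecture for all varieties which are not of general type, with a bound that is polynomial in $c$.

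We work over $\mathbb C$, and varieties are irreducible.

\begin{Thm}\label{thm.main}
There is an absolute constant $C$ with the following property. Let $X\subset\PP^{n+c}$ be a smooth projective variety of dimension $n$ and codimension $c\geq2$ such that
\begin{equation}\label{range}
n\ \geq\ C\,c^4\log c\,.
\end{equation}
If $X$ is not of general type, then it is a complete intersection.
\end{Thm}

In this range the canonical bundle of $X$ is a power of $\cO_X(1)$, so the hypothesis says that $X$ is Fano or has trivial canonical bundle. It holds, for instance, if $X$ is covered by lines or has infinitely many automorphisms. The constant $C$ is effective, but we have not computed it. We do not reach the range $n>2c$ predicted by Hartshorne.

\subsection*{Finiteness and equations of low degree}
For a given codimension, Theorem \ref{thm.main} leaves only a bounded problem. It also gives a criterion in terms of the degrees of the equations.

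\begin{Cor}\label{cor.finite}
Fix $c\geq2$.
\begin{enumerate}
\item[(a)] The smooth varieties $X\subset\PP^{n+c}$, of all dimensions $n\geq c+2$, which are neither of general type nor complete intersections form finitely many families.
\item[(b)] Suppose that \eqref{range} holds and that a smooth $n$-fold $X\subset\PP^{n+c}$ is cut out as a scheme by forms of degrees $e_1\geq e_2\geq\cdots$. If $e_1+\dots+e_c\leq n+c+1$, then $X$ is a complete intersection.
\end{enumerate}
\end{Cor}

\subsection*{Vector bundles of small rank}
The companion problem in \cite{hartshorne} asks whether vector bundles of small rank on $\PP^N$ are direct sums of line bundles. Applying Theorem \ref{thm.main} to zero loci of sections, we obtain the following case of it.

\begin{Thm}\label{thm.bundles}
Let $E$ be a globally generated vector bundle of rank $r$ on $\PP^N$, where $N\geq r+Cr^4\log r$. If $c_1(E)\leq N+1$, then $E$ is a direct sum of line bundles.
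\end{Thm}

\subsection*{Method of the proof of Theorem \ref{thm.main}}
Put $N=n+c$. By the Barth--Larsen theorem, the Chern roots of the normal bundle of $X$ can be regarded as complex numbers $z_1,\dots,z_c$. For a complete intersection they are the degrees of the equations. In general, positivity of the normal bundle confines them to a thin sector around the real axis.

The Hilbert polynomial of $X$ is an alternating sum of binomial coefficients $\binom{N+k-z}{N}$, where $z$ runs through the partial sums of the roots. As $X$ is not of general type, we have $\sum z_i\leq N+1$, and most of these binomial coefficients are then very small. Let $x$ be the least real part of a root. Since the Hilbert polynomial takes integer values, the roots with real part near $x$ turn out to be real or very nearly so. This allows us to show that $X$ lies on a hypersurface of degree $k=\lfloor x+\frac12\rfloor$.

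On the other hand, none of $0,1,\dots,k-1$ is a root, and therefore many $k$-secant lines of $X$ pass through each point outside $X$. If the hypersurface were singular at a point of $X$, one of these lines would meet it $k+1$ times. So it is smooth along $X$, and we repeat the argument inside it.

\subsection*{Related work}
A smooth variety whose degree is small compared with its dimension is a complete intersection, by work of Hartshorne \cite[Theorem 3.3]{hartshorne} and of Barth and Van de Ven \cite{barth-icm}; see also \cite{bel,ess}. The case $\deg X\leq n-1$, conjectured by Barth and Ionescu, has recently been settled in \cite{small-degree}. These results do not cover the Fano case, where the degree can be as large as $\lfloor N/c\rfloor^c$. Ionescu and Russo \cite{ionescu-russo} proved Hartshorne's conjecture for varieties cut out by quadrics. For $c=2$, Theorem \ref{thm.main} holds for all $n\geq4$ by Ballico and Chiantini \cite{ballico-chiantini}; see also \cite{holme-schneider}.

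Several of our tools come from the codimension two theory. The use of multisecant lines through a point, counted by a product of top Chern classes of twists of the normal bundle, is due to Ran \cite{ran}. We construct these lines by iterated residual intersections, as in Kleiman's multiple point theory \cite{kleiman}. Positivity of Segre classes and integrality conditions of Schwarzenberger type are classical ways to restrict the Chern classes in codimension two, see \cite{holme-schneider}. In higher codimension we replace the former by a theorem of Schoenberg \cite{schoenberg}.

\section{Chern roots of the normal bundle}\label{section.roots}

In this section we fix notation and collect the basic properties of the Chern roots. Until the end of the proof of Theorem \ref{thm.main}, the variety $X\subset\PP^N$ satisfies the hypotheses of that theorem. We write $h$ for the hyperplane class and $\cN$ for the normal bundle. All constants implied by $O(\cdot)$ are absolute. By \eqref{range}, a large enough choice of $C$ makes
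\begin{equation}\label{small}
c^4\log N/n
\end{equation}
smaller than any given positive number, uniformly in $c$ and $n$. We use this without further comment.

The restriction $H^i(\PP^N,\Z)\to H^i(X,\Z)$ is an isomorphism for $i\leq n-c$ \cite{barth,larsen}. Hence $c_i(\cN)=a_ih^i$ with $a_i\in\Z$. We define the \emph{roots} $z_1,\dots,z_c\in\mathbb C$ by
\[
1+a_1t+\dots+a_ct^c=\prod_{i=1}^c(1+z_it),
\]
and we put $z_S\coloneqq\sum_{i\in S}z_i$ for $S\subset\{1,\dots,c\}$. The self-intersection formula gives $\prod z_i=\deg X$. The canonical class $(a_1-N-1)h$ is not ample, so
\begin{equation}\label{sum}
z_1+\dots+z_c\ \leq\ N+1.
\end{equation}

\begin{Lem}\label{lem.sector}
Every root has $\re z_i\geq1$, and for every $S$ we have
\begin{equation}\label{sector}
|\im z_S|\ \leq\ \frac{4c^2}{n}\re z_S\ \leq\ 5c^2 .
\end{equation}
\end{Lem}

\begin{proof}
We use the following theorem of Schoenberg \cite{schoenberg}. Let $e_0+e_1t+\dots+e_mt^m$ be a real polynomial with $e_0,e_m>0$, and put $e_i=0$ for all other $i$. If all minors of order at most $q$ of the matrix $(e_{b-a})_{a,b\geq0}$ are non-negative, then the polynomial has no zero with $|\arg t|<q\pi/(m+q-1)$.

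The bundle $\cN(-1)$ is a quotient of $T_{\PP^N}(-1)|_X$, so it is globally generated. Its Chern classes are $e_ih^i$, where $e_i$ are the elementary symmetric functions of $z_1-1,\dots,z_c-1$. Its Schur classes are represented by non-negative cycles \cite[Example 12.1.7]{fulton}. Thus every Schur function of degree at most $n$ is non-negative at $(z_1-1,\dots,z_c-1)$.

Let $q=\lfloor n/c\rfloor$. A minor of order at most $q$ of $(e_{b-a})$ is either zero or a skew Schur function of degree at most $qc\leq n$. Skew Schur functions are sums of Schur functions \cite[I.5, I.9]{macdonald}, so these minors are non-negative. The zeros of $\sum e_it^i$ are the numbers $-1/(z_i-1)$ with $z_i\neq1$. Therefore either $z_i=1$ or
\[
|\arg(z_i-1)|\ \leq\ \frac{(c-1)\pi}{c+q-1}\ \leq\ \frac{\pi c^2}{n}\,.
\]
This gives $\re z_i\geq1$ and the first inequality in \eqref{sector}. The second follows from \eqref{sum}.
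\end{proof}

For an integer $m\geq0$ consider the polynomial
\[
B_m(y)\coloneqq\binom{m+y}{m}=\frac{(y+1)\cdots(y+m)}{m!},
\]
and write $B\coloneqq B_N$. Then $B(y)$ is the coefficient of $h^N$ in $e^{yh}\big(h/(1-e^{-h})\big)^{N+1}$. Since $\int_Xh^n=\prod z_i$, the Hirzebruch--Riemann--Roch formula gives
\begin{equation}\label{hilbert}
\chi(\cO_X(k))=\int_Xe^{kh}\Big(\frac{h}{1-e^{-h}}\Big)^{N+1}\prod_{i=1}^c\frac{1-e^{-z_ih}}{z_ih}
=\sum_S(-1)^{|S|}B(k-z_S).
\end{equation}

\begin{Def}
Let $F_1,\dots,F_j$ be forms of degrees $d_1,\dots,d_j$ vanishing on $X$, where $0\leq j\leq c$. We call this sequence \emph{transverse} if the differentials of the $F_i$ define a surjection $\cN\to\bigoplus_{i\leq j}\cO_X(d_i)$.
\end{Def}

\begin{Lem}\label{lem.integral}
The scheme $V$ defined by a transverse sequence $F_1,\dots,F_j$ is an integral complete intersection of codimension $j$, smooth along $X$. In particular $V=X$ if $j=c$.
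\end{Lem}

\begin{proof}
By definition $V$ is smooth of codimension $j$ at each point of $X$, so only one of its components meets $X$. Every component has dimension at least $N-j\geq N-n$, and hence meets $X$. So $V$ is an irreducible, generically reduced complete intersection, and therefore it is reduced.
\end{proof}

Fix a transverse sequence with $j<c$, and let $r\coloneqq c-j$ and $J\coloneqq\{1,\dots,j\}$. The kernel of $\cN\to\bigoplus\cO_X(d_i)$ is the normal bundle $\cN_{X/V}$. So we may number the roots in such a way that $z_i=d_i$ for $i\in J$ and
\begin{equation}\label{relative}
c(\cN_{X/V})=\prod_{i>j}(1+z_ih)=1+b_1h+\dots+b_rh^r,\qquad b_i\in\Z.
\end{equation}
We define
\begin{equation}\label{def.x}
x\coloneqq\min_{i>j}\ \re z_i\ \geq 1 .
\end{equation}

\section{The Hilbert polynomial near the smallest root}

We keep the transverse sequence of length $j<c$ fixed above. The aim of this section is to find one more equation.

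\begin{Prop}\label{prop.equation}
There is a form of degree $\lfloor x+\frac12\rfloor$ which vanishes on $X$ but not on $V$.
\end{Prop}

Let $k\geq1$ be an integer. By Kodaira vanishing, \eqref{hilbert} computes $h^0(\cO_X(k))$. We have $h^0(\cO_{\PP^N}(t))=B(t)$ for all integers $t\geq-N$. So by \eqref{sum} and the Koszul complex, the degree $k$ part of the homogeneous coordinate ring of $V$ has dimension $\sum_{S\subset J}(-1)^{|S|}B(k-z_S)$. This exceeds $h^0(\cO_X(k))$ by the integer
\begin{equation}\label{psi}
\Psi(k)\coloneqq\sum_{S\not\subset J}(-1)^{|S|-1}B(k-z_S).
\end{equation}
Hence it is enough to show that $\Psi(\lfloor x+\frac12\rfloor)>0$.

We begin by estimating the terms of \eqref{psi}. For $0<\re\zeta<N+1$, the reflection formula gives
\begin{equation}\label{gamma}
B(-\zeta)=\frac{\Gamma(N+1-\zeta)}{\Gamma(1-\zeta)\,N!}=\frac{\sin\pi\zeta}{\pi}\int_0^1t^{\zeta-1}(1-t)^{N-\zeta}\,dt .
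\end{equation}
The first equality also holds for $\re\zeta\leq0$. From the second we get
\begin{equation}\label{beta}
|B(-\zeta)|\ \leq\ e^{\pi|\im\zeta|}\,\phi(\re\zeta),\qquad\text{where}\quad \phi(w)\coloneqq\frac{\Gamma(w)\Gamma(N+1-w)}{N!}\,.
\end{equation}
The function $\phi$ is convex on $(0,N+1)$ and satisfies $\phi(N+1-w)=\phi(w)$, so it decreases on $(0,\frac{N+1}2]$. Moreover $\phi(1)=1/N$ and
\begin{equation}\label{ratio}
\frac{\phi(w+1)}{\phi(w)}=\frac{w}{N-w}\ \leq\ \frac{2c}{N}\qquad\text{for }0<w\leq c .
\end{equation}

\begin{Lem}\label{lem.middle}
Let $k$ and $v$ be integers with $c^2\leq v\leq20c^2$. Then the sum of $|B(k-z_S)|$ over all $S$ with $v\leq\re z_S-k\leq N+1-v$ is at most $N^{-v/2}$.
\end{Lem}

\begin{proof}
We have $\phi(v)\leq\binom Nv^{-1}\leq(v/N)^v$. By \eqref{sector} and \eqref{beta}, the sum is at most
\[
2^c\,e^{5\pi c^2}(v/N)^v\ \leq\ (e^{17}v/N)^v .
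\]
Since \eqref{small} is small, $e^{17}v\leq\sqrt N$.
\end{proof}

For bounded $y$, the number $B(y)$ behaves like $N^y/\Gamma(1+y)$. To control its argument we need $\im y$ to be small compared with $1/\log N$. Lemma \ref{lem.sector} provides this for small roots only. For large roots we use the integrality of $\Psi$. From now on we put $T\coloneqq c^2$.

\begin{Lem}\label{lem.integer}
Suppose $x\geq40c^2$. Then every root with real part at most $x+T+1$ is an integer.
\end{Lem}

\begin{proof}
Let $u\coloneqq20c^2$, so that $x\geq2u$. For $k\in\Z$ define
\[
f(k)\coloneqq\begin{cases}\sum_{i>j}B(k-z_i)&\text{if }k>x-u,\\ 0&\text{otherwise,}\end{cases}
\qquad
g(k)\coloneqq\sum_{S'\subset J}(-1)^{|S'|}f(k-z_{S'}).
\]

\textbf{Step 1.} We claim that
\begin{equation}\label{f.small}
|f(k)|\ \leq\ u^cN^{-u/2}\qquad\text{for all }k\leq x-T.
\end{equation}
Let $x-u<k\leq x-T$. Then $k>u$, so every $S\not\subset J$ satisfies
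\[
T\ \leq\ \re z_S-k\ \leq\ N+1-u .
\]
Lemma \ref{lem.middle} with $v=T$ gives $|\Psi(k)|<1$, and hence $\Psi(k)=0$.

Now $g(k)$ is the part of the sum \eqref{psi} indexed by the sets $S'\cup\{i\}$ with $S'\subset J$, $i>j$ and $k-z_{S'}>x-u$. Every other set $S$ in \eqref{psi} has $\re z_S-k\geq u$. This is immediate if $S$ has exactly one element outside $J$. If it has at least two, then $\re z_S-k\geq2x-k\geq u$. So Lemma \ref{lem.middle} with $v=u$ gives
\[
|g(k)|=|g(k)-\Psi(k)|\ \leq\ N^{-u/2}.
\]
For $k\leq x-u$ we have $g(k)=0$. The identity $\sum g(k)t^k=\prod_{i\leq j}(1-t^{d_i})\sum f(k)t^k$ of formal series gives
\[
f(k)=\sum_{\nu_1,\dots,\nu_j\geq0}g(k-\nu_1d_1-\dots-\nu_jd_j).
\]
For $k\leq x-T$, only the terms with all $\nu_i<u$ can be non-zero. This proves \eqref{f.small}.

\textbf{Step 2.} Let $k_0\coloneqq\lfloor x\rfloor-T$ and $m\coloneqq N-c$. For $i>j$ put $y_i\coloneqq k_0-z_i$, so that $|y_i|\leq2N$. For a polynomial $Q$, define
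\[
\Lambda(Q)\coloneqq\sum_{i>j}B_m(y_i)\,Q(y_i).
\]
We claim that if $Q$ is monic of degree at most $c$ and all its zeros have modulus at most $2N$, then
\begin{equation}\label{lambda}
|\Lambda(Q)|\ \leq\ (4N)^c\,N^{-9c^2}.
\end{equation}
For $0\leq t\leq c$ we have $k_0-t>x-u$, so $f(k_0-t)=\sum_{i>j}B_N(y_i-t)$. Since $B_l(y)-B_l(y-1)=B_{l-1}(y)$, taking differences in \eqref{f.small} gives
\[
\Big|\sum_{i>j}B_{m+s}(y_i)\Big|\ \leq\ (2u)^cN^{-u/2}\ \leq\ N^{-9c^2}\qquad\text{for }0\leq s\leq c.
\]
Let $Q_s(y)\coloneqq(y+m+1)\cdots(y+m+s)$. Then $B_mQ_s=(m+1)\cdots(m+s)B_{m+s}$, so $|\Lambda(Q_s)|\leq N^sN^{-9c^2}$. We also have
\[
(y-\alpha)\,Q_s=Q_{s+1}-(\alpha+m+s+1)\,Q_s .
\]
By induction on $e$, it follows that
\[
\big|\Lambda\big((y-\alpha_1)\cdots(y-\alpha_e)\,Q_s\big)\big|\ \leq\ (4N)^eN^sN^{-9c^2}
\]
whenever $e+s\leq c$ and all $|\alpha_l|\leq2N$. The case $s=0$ is \eqref{lambda}.

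\textbf{Step 3.} Suppose for a contradiction that some root $z_i\notin\Z$ has $\re z_i\leq x+T+1$. Then $i>j$, and we write $\gamma\coloneqq y_i$. By \eqref{relative}, the distinct numbers among $y_{j+1},\dots,y_c$ are the zeros of a monic squarefree polynomial $P\in\Z[y]$. Take $Q=P/(y-\gamma)$. Then $\Lambda(Q)$ is a positive integer multiple of $B_m(\gamma)P'(\gamma)$. We bound both factors from below.

The number $P'(\gamma)$ is a non-zero algebraic integer with at most $c$ conjugates, each of modulus at most $(4N)^c$. Its norm has modulus at least one, so
\[
|P'(\gamma)|\ \geq\ (4N)^{-c^2}.
\]
Let $l_0$ be an integer nearest to $-\re\gamma$, so that $T\leq l_0\leq2T+2$. As $\gamma\notin\Z$, the same argument gives $|\gamma+l_0|\geq(4N)^{-c}$. For $l\neq l_0$ we have $|\gamma+l|\geq|l-l_0|-\frac12$. Therefore
\[
|B_m(\gamma)|\ \geq\ \frac{(4N)^{-c}}{4}\,\frac{(m-l_0-1)!}{m!}\ \geq\ (4N)^{-c}N^{-2c^2-4}.
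\]
Comparing with \eqref{lambda}, and using $4N\leq N^2$ and $c\geq2$, we get
\[
N^{-9c^2}\ \geq\ (4N)^{-c^2-2c}N^{-2c^2-4}\ \geq\ N^{-7c^2},
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.equation}]
Let $\beta\coloneqq168c^4/n$. For every $S\subset\{1,\dots,c\}$,
\begin{equation}\label{almost.real}
\re z_S\leq x+T+1\quad\Longrightarrow\quad|\im z_S|\leq\beta .
\end{equation}
Indeed, if $x<40c^2$ this follows from \eqref{sector}, and otherwise $z_S$ is an integer by Lemma \ref{lem.integer}. Note that $\beta\log N$ is as small as we like. In particular $e^{\pi\beta}\leq2$.

Put $k\coloneqq\lfloor x+\frac12\rfloor\geq1$ and $\sigma\coloneqq k-x\in(-\frac12,\frac12]$. For $S\not\subset J$ with complement $\overline S$, let $w_S\coloneqq\re z_S-k$. All roots have real part at least one, so \eqref{sum} and \eqref{def.x} give
\begin{equation}\label{w}
w_S\ \geq\ |S|-1-\sigma,\qquad N+1-w_S\ \geq\ k+\re z_{\overline S}\ \geq\ 1+|\overline S| .
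\end{equation}
We divide the terms of \eqref{psi} into five groups. In the first three, \eqref{almost.real} applies to $S$.

\textbf{Case i.} $|S|=1$ and $w_S<\frac34$. Here $z_S-k$ lies in a fixed compact set, so \eqref{gamma} and Stirling's formula give
\[
B(k-z_S)=\frac{N^{-w_S}}{\Gamma(1-w_S)}\,\big(1+O(\beta\log N)\big).
\]
As $0<\Gamma(1-w_S)<4$, the real part of this term is at least $\frac18N^{-w_S}$. These terms enter \eqref{psi} with positive sign, and one of them has $w_S=-\sigma$. So the real part of their sum is at least $\frac18N^\sigma$.

\textbf{Case ii.} $|S|=1$ and $\frac34\leq w_S<T$. By \eqref{beta}, these terms contribute at most $2c\,\phi(\frac34)=O(cN^{-3/4})$ in absolute value.

\textbf{Case iii.} $|S|\geq2$ and $w_S<T$. By \eqref{beta}, \eqref{ratio} and \eqref{w}, the contribution is at most
\[
2\sum_{s=2}^cc^s\,\phi(s-1-\sigma)\ \leq\ 2c^2\phi(1-\sigma)\sum_{s\geq0}\Big(\frac{2c^2}N\Big)^s=O(c^2N^{\sigma-1}).
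\]

\textbf{Case iv.} $T\leq w_S\leq N+1-T$. By Lemma \ref{lem.middle}, the contribution is at most $N^{-2}$.

\textbf{Case v.} $w_S>N+1-T$. Then $\re z_{\overline S}<T$ by \eqref{w}. The sum of all the roots is real, so \eqref{almost.real} gives $|\im z_S|=|\im z_{\overline S}|\leq\beta$. By \eqref{w} and the symmetry of $\phi$, the contribution is at most
\[
2\sum_{s=0}^cc^s\,\phi(1+s)=O(N^{-1}).
\]

Since $N^\sigma\geq N^{-1/2}$, adding up gives
\[
\Psi(k)\ \geq\ N^\sigma\Big(\tfrac18-O\big(cN^{-1/4}\big)\Big)\ >\ 0 .\qedhere
\]
\end{proof}

\section{Transversality of the new equation}

In this section we prove Theorem \ref{thm.main}. We keep the notation of Section \ref{section.roots}, and first construct multisecant lines of $X$ which lie in $V$.

Fix a point $p\in V\setminus X$. The lines through $p$ are parametrised by $\PP^{N-1}$, whose hyperplane class we denote by $\eta$. The universal line is the blow-up of $\PP^N$ at $p$. Its exceptional section has class $h-\eta$, and
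\begin{equation}\label{blowup}
h^2=h\eta .
\end{equation}
Let $\cL\subset\PP^{N-1}$ be the set of lines through $p$ contained in $V$. It is defined by $d_1+\dots+d_j$ equations. For an integer $t\geq0$ put
\begin{equation}\label{def.m}
m_t\coloneqq N-1-\sum_{i\leq j}d_i-t(r-1)=n-\sum_{i\leq j}(d_i-1)-(r-1)(t-1).
\end{equation}

\begin{Lem}\label{lem.secant}
Let $0\leq t<x+1$ and suppose $m_t\geq0$. Then there are a projective variety $W$ of dimension $m_t$, a morphism $W\to\cL$, $w\mapsto\ell_w$, with $\int_W\eta^{m_t}\neq0$, and morphisms $p_1,\dots,p_t\colon W\to X$ with $p_i(w)\in\ell_w$, such that for every $w\in W$ the divisor $p_1(w)+\dots+p_t(w)$ on $\ell_w$ is contained in the scheme $\ell_w\cap X$.
\end{Lem}

\begin{proof}
For $t=0$, take any subvariety of $\cL$ of dimension $m_0$. Now suppose that $W$ has been constructed for some $t<x$, and that $m\coloneqq m_{t+1}=m_t+1-r$ is non-negative. We construct the variety for $t+1$.

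Let $\cP\to W$ be the pull-back of the universal line and $g\colon\cP\to V$ the evaluation map. The $p_i$ define sections of $\cP\to W$, whose sum is a Cartier divisor $D$. Each of them is disjoint from the exceptional section, on which $h$ is trivial. Hence $\cO_{\cP}(D)\cong g^*\cO(t)$.

The divisor $D$ is finite and flat over the reduced scheme $W$, and its fibres lie in $Y\coloneqq g^{-1}(X)$. So $D\subset Y$ as schemes. Let $R$ be the residual scheme, defined by $I_Y=I_D\cdot I_R$. Since $V$ is smooth along $X$, the embedding $X\subset V$ is regular of codimension $r$. The residual intersection theorem \cite[Theorem 9.2]{fulton} gives a class $\rho\in A_m(R)$ such that
\begin{equation}\label{residual}
X\cdot\cP=\sum_{l=1}^r(-1)^{l-1}c_{r-l}(g^*\cN_{X/V})\cap D^l+\rho\qquad\text{in }A_m(Y).
\end{equation}

We compute degrees with respect to $\eta$. The Thom class of $X$ in $V$ defines a class in $H^{2r}(V,\Q)$. This group is spanned by $h^r$, by the Lefschetz theorem, which holds for singular complete intersections too. The Thom class restricts on $X$ to $c_r(\cN_{X/V})$, so our class equals $b_rh^r$. By \cite[Theorem 19.2]{fulton} and \eqref{blowup}, the left hand side of \eqref{residual} has degree
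\[
b_r\int_{\cP}h^r\eta^m=b_r\int_W\eta^{m_t}.
\]
Similarly, with $b_0=1$, the class $c_{r-l}(g^*\cN_{X/V})\cap D^l$ has degree $b_{r-l}\,t^l\int_W\eta^{m_t}$. Therefore
\[
\int_\rho\eta^m=\sum_{l=0}^r(-t)^l\,b_{r-l}\int_W\eta^{m_t}=\prod_{i>j}(z_i-t)\int_W\eta^{m_t}.
\]
This is non-zero because $t<x$. So $R$ contains a variety $W'$ of dimension $m$ with $\int_{W'}\eta^m\neq0$.

A point of $W'$ is a pair $(w,q)$ with $q\in\ell_w$. We pull back $p_1,\dots,p_t$ to $W'$ and set $p_{t+1}(w,q)\coloneqq q$. Restricting $I_Y=I_D\cdot I_R$ to $\ell_w$ shows that $\ell_w\cap X$ contains the divisor $p_1(w)+\dots+p_t(w)+q$, as required.
\end{proof}

\begin{Prop}\label{prop.transverse}
Let $F$ be a form of degree $k<x+1$ which vanishes on $X$ but not on $V$. If $m_k\geq2c$, then the sequence $F_1,\dots,F_j,F$ is transverse.
\end{Prop}

\begin{proof}
Let $\Sigma\subset X$ be the zero locus of the section $dF$ of $\cN_{X/V}^\vee(k)$. We need to show that $\Sigma$ is empty. Suppose it is not. Then $\dim\Sigma\geq n-r\geq N-2c$.

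Choose $p\in V$ with $F(p)\neq0$, and apply Lemma \ref{lem.secant} with $t=k$. As $p_1(w)\neq p$ for all $w$, we have $p_1^*h=\eta$. So $p_1(W)$ has dimension $m_k\geq2c$, and it meets $\Sigma$ in a point $q=p_1(w)$. A local equation of $F|_V$ at $q$ lies in $\mathfrak m_q\cdot I_{X/V}$. Hence $F|_{\ell_w}$ vanishes on the divisor $q+p_1(w)+\dots+p_k(w)$, which has degree $k+1$. So $F$ vanishes on $\ell_w$, which contradicts $F(p)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We construct transverse sequences $F_1,\dots,F_j$ by induction on $j$, starting from the empty one. While $j<c$, we also require that
\begin{equation}\label{induction}
d_i\ \leq\ x+\tfrac12\qquad\text{for all }i\leq j,
\end{equation}
where $x$ is defined by \eqref{def.x}.

Given such a sequence with $j<c$, Proposition \ref{prop.equation} provides a form $F$ of degree $k=\lfloor x+\frac12\rfloor$ which vanishes on $X$ but not on $V$. We check that $m_k\geq2c$. If $x<4c$, then \eqref{def.m} and \eqref{induction} give $m_k\geq n-4c^2\geq2c$. If $x\geq4c$, we use the inequality
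\[
\sum_{i\leq j}(d_i-1)+r(x-1)\ \leq\ n+1,
\]
which follows from \eqref{sum}. Together with $k\leq x+\frac12$, it gives
\[
m_k\ \geq\ x-2-\frac{r-1}2\ \geq\ 2c .
\]

Thus $F_1,\dots,F_j,F$ is transverse by Proposition \ref{prop.transverse}. Passing to this longer sequence removes one root from the minimum in \eqref{def.x}. So $x$ does not decrease, and \eqref{induction} is preserved. After $c$ steps we have a transverse sequence of length $c$, and $X$ is a complete intersection by Lemma \ref{lem.integral}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.finite}]
In both parts $n\geq c+2$, so $c_1(\cN)=a_1h$ for an integer $a_1$.

(a) By Theorem \ref{thm.main}, only finitely many $n$ occur. For each of them boundedness is due to Schneider \cite{schneider}, and we include the short argument. The bundle $E=\cN(-1)$ is globally generated, with $c_1(E)=(a_1-c)h$ and $0\leq a_1-c\leq n+1$. Positivity of Schur classes gives $\int_Xc_i(E)h^{n-i}\leq\int_Xc_1(E)^ih^{n-i}$. Hence
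\[
(\deg X)^2=\int_Xc_c(\cN)h^{n-c}=\sum_{i=0}^c\int_Xc_i(E)h^{n-i}\ \leq\ (n+2)^c\deg X .
\]
Smooth subvarieties of $\PP^{n+c}$ of bounded degree form finitely many families.

(b) The equations give a surjection $\bigoplus\cO_X(-e_i)\to\cN^\vee$. Taking $c$-th exterior powers, we get $a_1\leq e_1+\dots+e_c\leq n+c+1$. So $X$ is not of general type, and Theorem \ref{thm.main} applies.
\end{proof}

\section{Splitting of globally generated bundles}

To pass from zero loci back to bundles, we need the following standard variant of Horrocks' criterion.

\begin{Lem}\label{lem.horrocks}
Let $X\subset\PP^N$ be a complete intersection of dimension at least two, $E$ a vector bundle on $\PP^N$, and $G$ a direct sum of line bundles on $\PP^N$. If $E|_X\cong G|_X$, then $E\cong G$.
\end{Lem}

\begin{proof}
We drop the equations of $X$ one at a time. So let $X$ be cut out by a form of degree $d$ on a complete intersection $Y$ with $\dim Y=\dim X+1$. It is enough to show that $E|_Y\cong G|_Y$.

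Put $M\coloneqq(G^\vee\otimes E)|_Y$. We have $H^1(X,M(t)|_X)=0$ for all $t$, so $H^1(Y,M(t-d))\to H^1(Y,M(t))$ is always surjective. These groups vanish for $t\ll0$ because $Y$ is Cohen--Macaulay, and hence they vanish for all $t$. So the given isomorphism extends to a map $G|_Y\to E|_Y$. As $c_1(E)=c_1(G)$, its determinant lies in $H^0(\cO_Y)=\mathbb C$. It is non-zero on $X$, so the map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.bundles}]
We use induction on $r$, the case $r=1$ being trivial. Let $X$ be the zero scheme of a general section of $E$.

If $X$ is empty, then $E/\cO$ is a globally generated bundle of rank $r-1$ with the same first Chern class. It splits by induction. Line bundles on $\PP^N$ have no $H^1$, so $E$ splits as well.

Otherwise $X$ is smooth of codimension $r$, and it is connected because $N\geq2r$. Its canonical bundle is $\cO_X(c_1(E)-N-1)$, so $X$ is not of general type. By Theorem \ref{thm.main} it is a complete intersection, say of type $(d_1,\dots,d_r)$. Then $E|_X\cong\cN\cong\bigoplus\cO_X(d_i)$, and $E$ splits by Lemma \ref{lem.horrocks}.
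\end{proof}

\end{document}
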